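\documentclass[a4paper,leqno,12pt]{article}

\usepackage{amssymb,latexsym,amsfonts,amsthm,amsmath}

\def\proclaim #1. #2\par{\medbreak\indent{\bf#1.\enspace}
{\sl#2}\par\medbreak}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\Qc}{\mathbf Q^{\rm cm}}
\newcommand{\Mp}{{\rm Mp}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\SO}{{\rm SO}}

\begin{document}

\title{Periods of motives and ratios of $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deligne's conjecture expresses the ratio of two critical values of opposite parity
of a Hilbert modular $L$-function by the periods of a motive of rank two.
We prove this for every newform with trivial central character and weights at least $4$,
whether or not it occurs on a Shimura curve. The motive is taken from an orthogonal
Shimura threefold. Over a real quadratic field the formula is Galois equivariant
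and gives Oda's conjecture on the Hodge structure of the Hilbert modular surface
in these weights. In higher degree it is obtained up to algebraic factors.
\end{abstract}

\bigskip

In 1959 Shimura [Sh1] derived ratios of critical values of $L(s,\Delta)$
from the relations satisfied by a $1$-cocycle. Half a century later Yoshida [Y3]
used a $2$-cocycle to produce such ratios for Hilbert modular forms of level one
over $\Q(\sqrt5)$ and $\Q(\sqrt{13})$. Each of these ratios compares two
values of the same parity. The ratio of two values of opposite parity is expected to
be transcendental, and Deligne's conjecture [D] predicts it in terms of
the Hodge structure of a motive. The purpose of this paper is to prove this prediction
for a class of forms which includes all those in Yoshida's tables.

We first recall what is predicted. Let $F$ be a totally real field of degree $n$
and let $J$ be the set of its real places. Let $\Omega$ be a Hilbert newform
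with trivial central character and of weight $(k_\tau)_{\tau\in J}$.
We normalize $L(s,\Omega)$ so that its center is $s=2$.
Let $E$ be a number field containing the Hecke eigenvalues. As in [D], we regard
$L$-values and periods as elements of $E\otimes\C$, and we write $a\sim b$ if
$a\in E^\times b$. Shimura [Sh2] proved that there are periods $u^\varepsilon$,
$\varepsilon\in\{\pm\}^J$, such that
\begin{equation}
\frac{L(m,\Omega\otimes\chi)}{(2\pi i)^{nm}G(\chi)}\in E(\chi)\,u^\varepsilon,
\qquad \varepsilon(\sigma)=(-1)^m\chi_\sigma(-1),
\tag{1}
\end{equation}
for every critical integer $m$ and every Hecke character $\chi$ of finite order.
Here $G(\chi)$ is the Gauss sum.
A motive $M$ of rank two over $F$ with $L(s,M)=L(s,\Omega)$ has two periods
$c_\sigma^\pm$ at each $\sigma\in J$. Deligne's conjecture for
the twists of $M$ implies (cf.\ [Y1]) that
\begin{equation}
\frac{u^\varepsilon}{u^{\varepsilon'}}\sim
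\prod_{\sigma\in J}\frac{c_\sigma^{\varepsilon(\sigma)}}{c_\sigma^{\varepsilon'(\sigma)}}.
\tag{2}
\end{equation}

For $F=\Q$ this is immediate, because one cohomology group contains $M$
and is paired with the cycles which compute the $L$-values.
For $n\geq2$ these cycles lie on the Hilbert modular variety $X$. The part $H(\Omega)$
of its middle cohomology which belongs to $\Omega$ has rank $2^n$, and $M$ has to be
found elsewhere. Formula (2) then says that $H(\Omega)$ is, up to a Tate twist,
the tensor product of the Hodge structures $M_\sigma$, $\sigma\in J$.
In weight two this is Oda's conjecture [O2], [O3].
The known comparisons take $M$ from a Shimura curve; see [O3] and, for the
present state of the problem in weight two, Guitart--Molina [GM].
If $n$ is even and $\Omega$ is square integrable at no finite place, there is no such curve.
This is the case for every form of level one over a real quadratic field.
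Blasius and Rogawski [BR] constructed motives for these forms, when some weight exceeds $2$,
from Picard modular surfaces. We know of no proof of (2) for those motives.

For $\sigma\in J$, let $\sigma\varepsilon$ denote $\varepsilon$ with its sign at $\sigma$ reversed.
We will prove:

\proclaim Theorem. Let $n\geq2$ and let $\Omega$ be a Hilbert newform of any level
with trivial central character and with $k_\tau\geq4$ for every $\tau$.
There is a motive $M$ of rank two over $F$, with coefficients in a totally real field $E$,
such that $L(s,M)=L(s,\Omega)$ and the following assertions hold.
\newline
(i) There is $\varepsilon_0\in\{\pm\}^J$ such that (2) holds for the pair
$(\varepsilon_0,\sigma\varepsilon_0)$ for every $\sigma\in J$.
\newline
(ii) If $n=2$ and $J=\{\sigma,\tau\}$, then (2) holds for all $\varepsilon$, $\varepsilon'$,
and there is an isomorphism of Hodge structures with coefficients in $E$
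$$H(\Omega)(-2)\cong M_\sigma\otimes_E M_\tau .$$
(iii) For every $n$ and all $\varepsilon$, $\varepsilon'$, the formula (2) holds up to
a nonzero algebraic factor at each embedding of $E$.
\par

Up to a quadratic twist, $M$ is the part of the third cohomology of a compact Shimura threefold $Y$
which belongs to a lift of Saito--Kurokawa type. The threefold is attached to
a quadratic space of dimension $5$, and it exists for every $n$.

The proof of (i) rests on two observations. First, if $\gamma$ is a rational class in $M_\sigma$
on which the real Frobenius acts by $-1$, then the square of its $L^2$-norm is essentially
$c_\sigma^-/c_\sigma^+$. The totally geodesic real $3$-cycles on $Y$ supply such a class.
By the theorem of Kudla--Millson and Funke--Millson, their generating series has a component
$\gamma\otimes g$, where $g$ is a holomorphic form of half-integral weight.
Second, the same $g$ occurs in the theta series of a totally definite quinary space,
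in a component $\gamma^+\otimes g$, and the squared norm of $\gamma^+$ is algebraic.
Rallis' inner product formula gives both norms. In their quotient the Petersson norm of $g$
cancels, and we find
\begin{equation}
\frac{c_\sigma^-}{c_\sigma^+}\sim G(\chi)\,\frac{L(3,\Omega_1)}{L(3,\Omega_1\otimes\chi)}.
\tag{3}
\end{equation}
Here $\Omega_1$ is the quadratic twist of $\Omega$ which occurs on $Y$, the periods are those of its motive,
and $\chi$ is a quadratic character which is odd at $\sigma$ only.

The relation between periods over totally geodesic cycles and Fourier coefficients goes back,
in signature $(2,q)$, to Oda [O1] and Rallis--Schiffmann [RS].
Saito--Kurokawa lifts to inner forms were studied by Gan [Ga].
The idea of comparing inner product formulas for different signatures is due to Harris [Ha],
who used it for Petersson norms on unitary groups.
Ichino and Prasanna [IP] obtained isomorphisms of Hodge structures between quaternionic
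Shimura varieties by a different use of theta lifts.

The Theorem falls short of Deligne's conjecture in two respects.
It determines the critical values only up to one common factor, and it does not reach weight two.
We return to these points at the end.

\medskip

The paper is organized as follows. Section 1 collects what we need on periods.
In section 2 we review theta lifts to quinary spaces and compute two archimedean integrals.
The motive is constructed in section 3. In section 4 we follow the action of
${\rm Aut}(\C)$ on the generating series. The Theorem is proved in section 5.
Section 6 contains an example and a comparison with the case of Shimura curves.

\bigskip

{\bf Notation.} We write $k_\tau=2l_\tau+4$ and $\kappa_\tau=l_\tau+5/2$. Then $l_\tau\geq0$ is an integer.
We identify $\Omega$ with the representation of ${\rm PGL}(2,\A)$ which it generates,
where $\A$ is the adele ring of $F$. The finite adeles are denoted by $\A_f$.
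For $a\in F^\times$, $Na$ is its norm and $\chi_a$ is the character attached to $F(\sqrt a)$.
The discriminant of $F$ is $D_F$. A superscript $S$ on an $L$-function means that the Euler factors at
$S$ are omitted. We denote by $\Qc\subset\C$ the compositum of all CM-fields.
It contains all roots of unity and all totally real fields, and complex conjugation commutes
on it with every $\alpha\in{\rm Aut}(\C)$. We put $(a)_l=a(a+1)\cdots(a+l-1)$.

\bigskip

\centerline{\S1. Preparations on periods}

\medskip

{\bf 1.1.} Let $M$ be a motive over $F$ of rank two and odd weight, with coefficients in $E$.
Let $M_\sigma$ be its Betti realization at $\sigma\in J$. The real Frobenius $F_\sigma$
exchanges the two Hodge lines. Hence $M_\sigma$ has a basis $e^+$, $e^-$ with
$F_\sigma e^\pm=\pm e^\pm$. At every embedding of $E$, the upper step of the Hodge filtration
is spanned by a vector $te^++e^-$ with $t\neq0$. This defines
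$t_\sigma\in(E\otimes\C)^\times/E^\times$.

The periods $c_\sigma^\pm$ are the coordinates of the images of $e^\pm$ in the quotient of
the de Rham realization by that line. Therefore $t_\sigma c_\sigma^++c_\sigma^-=0$, and
\begin{equation}
t_\sigma\sim c_\sigma^-/c_\sigma^+ .
\tag{1.1}
\end{equation}
Thus the right-hand side of (2) depends only on the Hodge structures and the $F_\sigma$.
Let $I$ act as $i$ on the line spanned by $te^++e^-$ and as $-i$ on the other Hodge line,
which is spanned by $te^+-e^-$. Subtracting these two vectors, we get
\begin{equation}
Ie^-=i\,t_\sigma e^+ .
\tag{1.2}
\end{equation}
Twisting $M$ by a quadratic character $\chi$ replaces $t_\sigma$ by $t_\sigma^{\chi_\sigma(-1)}$.

\medskip

{\bf 1.2.} We will use two results on the periods in (1).
By Shimura [Sh2], Theorem 4.3,
\begin{equation}
u^\varepsilon u^{-\varepsilon}\sim u^{\varepsilon'}u^{-\varepsilon'}
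\qquad\text{for all }\varepsilon,\varepsilon'.
\tag{1.3}
\end{equation}
By the main theorem of Yoshida [Y2], which applies when all weights are at least $3$ and have the same parity,
there are at each embedding of $E$ numbers $d_\sigma^\pm\in\C^\times$ such that
\begin{equation}
u^\varepsilon\in\overline\Q^\times\prod_{\sigma\in J}d_\sigma^{\varepsilon(\sigma)}
\qquad\text{for all }\varepsilon .
\tag{1.4}
\end{equation}

{\bf 1.3.} On $X$ we take the local system
$\otimes_\tau({\rm Sym}^{k_\tau-2}\otimes\det^{1-k_\tau/2})$, which has weight $0$.
Let $H(\Omega)$ be the space of ${\rm PGL}(2,\A_f)$-homomorphisms from the finite part of $\Omega$ into
the $n$-th cuspidal cohomology. It is a Hodge structure of weight $n$ with coefficients in $E$.
The partial complex conjugations act on it, and it has a basis of eigenvectors $e_\varepsilon$,
one for each $\varepsilon\in\{\pm\}^J$.

Let $\omega_X$ be the holomorphic class. Its transforms under the partial conjugations span the
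Hodge decomposition. A place $\tau$ contributes $(l_\tau+2,-l_\tau-1)$ to the Hodge type, or the reverse pair
if the conjugation at $\tau$ has been applied. By the Mellin transform, the coefficients of $\omega_X$
are Shimura's periods. That is, for a suitable choice of the $e_\varepsilon$,
\begin{equation}
\omega_X\ \text{is proportional to}\ \sum_\varepsilon u^\varepsilon e_\varepsilon
\tag{1.5}
\end{equation}
(cf.\ [Hi], [RT], and for $n=2$ the formula (6) of [Y3]).

\proclaim Lemma 1.1. Suppose that $M_\sigma$ has Hodge types $(l_\sigma+3,-l_\sigma)$ and
$(-l_\sigma,l_\sigma+3)$ for every $\sigma$, and likewise for the conjugate weights at
the other embeddings of $E$. If (2) holds for all $\varepsilon$, $\varepsilon'$,
then $H(\Omega)(-n)\cong\otimes_\sigma M_\sigma$.
\par
{\bf Proof.} By (2) and (1.1), we can choose $b_\varepsilon\in E^\times$ so that the map
$e_\varepsilon\mapsto b_\varepsilon\otimes_\sigma e_\sigma^{-\varepsilon(\sigma)}$ sends (1.5)
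to a multiple of $\otimes_\sigma(t_\sigma e_\sigma^++e_\sigma^-)$.
This map carries the partial conjugation at $\sigma$ to $-F_\sigma$.
Hence it matches all the lines of the two Hodge decompositions, and their types agree
after the twist.

\bigskip

\centerline{\S2. Theta lifts to quinary spaces}

\medskip

{\bf 2.1.} Let $\psi$ be the standard character of $\A/F$, with $\psi_\tau(x)=e^{2\pi ix}$.
Let $\Mp$ be the metaplectic double cover of $\SL(2)$ and let $r$ denote right translation.
At a finite place we give $\SL(2,\mathcal O_v)$ the volume $1$. At a real place we use the measure
$4\pi\sinh 2t\,dt\,dk\,dk'$ on the elements $ka_tk'$, where $a_t={\rm diag}(e^t,e^{-t})$, $t\geq0$,
and $dk$, $dk'$ have mass $1$.

Let $\varrho$ be an irreducible genuine cuspidal representation of $\Mp(\A)$ which is orthogonal to the
unary theta series. Waldspurger [W1], [W2] attached to it a cuspidal representation $\Omega(\varrho)$ of
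${\rm PGL}(2,\A)$ and proved the following.
For a given $\Omega$ there are local representations $\varrho_v^+$ and, when $\Omega_v$ is square integrable,
$\varrho_v^-$. The $\varrho$ with $\Omega(\varrho)=\Omega$ are exactly the tensor products
$\otimes_v\varrho_v^{\pm}$ for which the product of the signs has a certain prescribed value.
Each occurs with multiplicity one. At $\tau\in J$ the two local representations are
the holomorphic and the antiholomorphic discrete series of weight $\kappa_\tau$.
The conjugate $\varrho^a$ of $\varrho$ by ${\rm diag}(a,1)$, $a\in F^\times$, has
$\Omega(\varrho^a)=\Omega(\varrho)\otimes\chi_a$. Its archimedean type differs from that of $\varrho$
exactly at the places where $a$ is negative.

Let $U$ be an anisotropic quadratic space of dimension $5$ over $F$.
Let $\omega$ be the Weil representation on the Schwartz--Bruhat functions on $U(\A)$,
with the inner product given by the self-dual measure. For $g\in\varrho$ we put
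$$
\theta(\phi,g)(h)=\int_{\SL(2,F)\backslash\SL(2,\A)}
\sum_{y\in U}(\omega(x)\phi)(h^{-1}y)\,\overline{g(x)}\,dx,\qquad h\in{\rm O}(U)(\A).
$$
These functions span $\Theta_U(\varrho)$. We have $\Theta_{aU}(\varrho^a)=\Theta_U(\varrho)$,
where $aU$ is $U$ with its form multiplied by $a$. Since ${\rm O}(U)=\SO(U)\times\{\pm1\}$,
we will also regard $\Theta_U(\varrho)$ as a representation of $\SO(U)(\A)$.
Put $\Omega_U=\Omega(\varrho)\otimes\chi_{\det U}$. We fix the normalization of $\Omega(\varrho)$
by (2.1) below.

\medskip

{\bf 2.2.} We list the known results which we use.

\smallskip

(A) If $\Theta_U(\varrho)\neq0$, it is irreducible, its components are the local theta lifts of the $\varrho_v$,
and its standard $L$-function is
\begin{equation}
L^S(s+\tfrac32,\Omega_U)\,\zeta_F^S(s+\tfrac12)\,\zeta_F^S(s-\tfrac12).
\tag{2.1}
\end{equation}
In the other direction, the lift to $\Mp(\A)$ of an irreducible automorphic representation of ${\rm O}(U)(\A)$
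of dimension greater than one is zero or irreducible and cuspidal.
(See [KR], \S7, and the Howe duality [GT].)

\smallskip

(B) Rallis' inner product formula ([GQT], Theorem 1.2 and \S11) reads
\begin{equation}
\int|\theta(\phi,g)(h)|^2dh=\int_{\SL(2,\A)}(\phi,\omega(x)\phi)\,(r(x)g,g)\,dx .
\tag{2.2}
\end{equation}
The left-hand side is taken over $\SO(U)(F)\backslash\SO(U)(\A)$ with total mass $1$.
The unramified factor of the right-hand side is $L_v(3,\Omega_U)/\zeta_v(4)$. For our $\varrho$
the integral converges absolutely, by the Ramanujan bound [B]. At a finite place, the local integral
is not identically zero if the local theta lift is nonzero.

\smallskip

(C) Let $v$ be finite. We have the conservation relations [SZ].
For an irreducible genuine representation of $\Mp(F_v)$, the dimensions of the first occurrences in the two Witt towers
of odd-dimensional spaces of a given discriminant add up to $8$.
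If a representation of ${\rm O}(U_v)$ has a nonzero lift to $\Mp(F_v)$, then its twist by $\det$ does not.

\smallskip

(D) Let $\Pi$ be an irreducible automorphic representation of $\SO(U)(\A)$ whose partial standard $L$-function has a pole
at $s=3/2$. Then some automorphic extension of $\Pi$ to ${\rm O}(U)(\A)$ has a nonzero theta lift to $\Mp(\A)$
([GJS], Theorem 1.1).

\smallskip

(E) Let $\mathcal V_l$ be the representation on the harmonic symmetric tensors of degree $l$.
In signature $(5,0)$, only lowest weight representations of $\Mp(\R)$ occur, and the holomorphic discrete series of weight $l+5/2$
lifts to $\mathcal V_l$. In signature $(2,3)$ it lifts to the discrete series $\mathcal D_l$ whose restriction to the identity component is
the sum of the holomorphic and the antiholomorphic discrete series of scalar weight $l+3$ ([O1], [RS], [L]).
All weights of $\SO(2)$ in $\mathcal D_l$ have absolute value at least $l+3$.
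The cohomology of $\mathcal D_l\otimes\mathcal V_l$ relative to $\SO(2)\times\SO(3)$ has dimension two.
It lies in degree $3$ and is represented by harmonic forms of bidegrees $(3,0)$ and $(0,3)$,
of Hodge types $(l+3,-l)$ and $(-l,l+3)$ (cf.\ [BW]).

\medskip

{\bf 2.3.} We now fix the archimedean Schwartz functions.
Take coordinates $x_1,\dots,x_5$ for an orthogonal basis $e_1,\dots,e_5$ with $(e_j,e_j)=\pm1$,
and put $\phi_0=\exp(-\pi\sum x_j^2)$. Let $P$ be the projection to the harmonic tensors.
In signature $(5,0)$ we put
$$
\phi_l^+(x)=P(x^{\otimes l})\,\phi_0(x).
$$
In signature $(2,3)$, let $e_1$ and $e_2$ be positive. Let $\omega_{a\mu}$, $a=1,2$, $\mu=3,4,5$, be the standard
basis of the cotangent space of the symmetric space. We take it to be orthonormal.
Put $D_a=x_a-\frac1{2\pi}\frac{\partial}{\partial x_a}$. The form of Kudla--Millson [KM]
and Funke--Millson [FM] is
$$
\phi_l=2^{-3/2}\,P\Big(\frac12\sum_aD_a\otimes e_a\Big)^l\,
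\bigwedge_{\mu=3}^5\Big(\sum_aD_a\otimes\omega_{a\mu}\Big)\,\phi_0 .
$$
Both $\phi_l^+$ and $\phi_l$ have weight $l+5/2$ under $\Mp(\R)$.

We decompose $\phi_l$ under $\SO(2)$ acting on the variable $x$.
Put $z=x_1+ix_2$, $D_\pm=D_1\pm iD_2$, $e_\pm=e_1\pm ie_2$ and
$\omega_{\pm,\mu}=\omega_{1\mu}\pm i\omega_{2\mu}$. Then
$\sum D_a\otimes e_a=\frac12(D_+\otimes e_-+D_-\otimes e_+)$ and $D_+^j\phi_0=2^jz^j\phi_0$.
Hence the two components of weight $\pm(l+3)$ are
\begin{equation}
2^{-3/2-l}\,z^{l+3}\phi_0\otimes e_-^{\otimes l}\otimes
(\omega_{-,3}\wedge\omega_{-,4}\wedge\omega_{-,5})
\tag{2.3}
\end{equation}
and its complex conjugate. We denote their sum by $\phi_l'$.
The other components have weights of smaller absolute value.
By (A) and (E), they contribute nothing to $\theta(\phi,g)$ when $\varrho$ is holomorphic of weight $l+5/2$ at this place.
So we may replace $\phi_l$ by $\phi_l'$ in such a lift.

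Let $w$ be a lowest weight vector of norm one in the holomorphic discrete series of weight $l+5/2$. Put
$$
Z(\phi)=\int_{\SL(2,\R)}(\phi,\omega(x)\phi)\,(r(x)w,w)\,dx .
$$
On the values of $\phi$ we use the Hermitian metric for which the $e_j$ and the $\omega_{a\mu}$ are orthonormal.

\proclaim Lemma 2.1. We have $Z(\phi_l^+)>0$ and $Z(\phi_l')=6(2\pi)^{-3}Z(\phi_l^+)$.
\par
{\bf Proof.} A unit vector of lowest weight $\lambda$, or of highest weight $-\lambda$,
has the matrix coefficient $(\cosh t)^{-\lambda}$ at $a_t$. We also have
$$
\int_0^\infty(\cosh t)^{-N}\,4\pi\sinh2t\,dt=\frac{8\pi}{N-2}.
$$
The components of $\phi_l^+$ are lowest weight vectors, so $N=2l+5$ in the definite case.
The classical formula for the zonal harmonic gives
$|P(x^{\otimes l})|^2=\frac{(3)_l}{2^l(3/2)_l}|x|^{2l}$, and
$\int|x|^{2l}\phi_0^2\,dx=2^{-5/2}(5/2)_l(2\pi)^{-l}$. Since $(3)_l=(l+2)!/2$ and
$(5/2)_l/(3/2)_l=(2l+3)/3$, we obtain
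$$
Z(\phi_l^+)=2^{-l-5/2}(2\pi)^{-l}\,\frac{(l+2)!}2\cdot\frac{2l+3}3\cdot\frac{8\pi}{2l+3}
=2^{-l-5/2}(2\pi)^{-l}(l+2)!\cdot\frac{4\pi}3 .
$$
The function $z^{l+3}\phi_0$ is the product of a vector of lowest weight $l+4$ in the two positive variables
and a vector of highest weight $-3/2$ in the three negative variables.
So $N=(l+4)+\frac32+(l+\frac52)=2l+8$ in the indefinite case. The squared norm of (2.3) is
$$
2^{-3-2l}\cdot2^l\cdot2^3\cdot2^{-5/2}(l+3)!\,(2\pi)^{-l-3}.
$$
The two terms of $\phi_l'$ take values in orthogonal lines and give the same contribution. Hence
$$
Z(\phi_l')=2\cdot2^{-l-5/2}(l+3)!\,(2\pi)^{-l-3}\cdot\frac{8\pi}{2l+6}
=2^{-l-5/2}(2\pi)^{-l-3}(l+2)!\cdot8\pi .
$$
This completes the proof.

\medskip

It will be essential that the quotient $6(2\pi)^{-3}$ does not depend on $l$.
Indeed ${\rm Aut}(\C)$ permutes the weights while the place $\sigma$ stays fixed.

\medskip

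{\bf 2.4.} Suppose that $U$ is positive definite at every real place, with the possible exception of one place $\sigma$
where its signature is $(2,3)$. Since $n\geq2$, $U$ is anisotropic.
Let $\phi_\infty$ be the product of the $\phi_{l_\tau}^+$ at the definite places and of
$\phi_{l_\sigma}$ at the indefinite one, if there is one.

\proclaim Proposition 2.2. Let $\varrho$ be holomorphic of weight $\kappa_\tau$ at every $\tau\in J$.
Assume that, at every finite place, $U_v$ is split or $\varrho_v$ is an irreducible principal series.
Then $\theta(\phi_\infty\otimes\phi,g)\neq0$ for some Schwartz--Bruhat function $\phi$ on $U(\A_f)$
and some holomorphic $g\in\varrho$.
\par
{\bf Proof.} The nonsplit tower begins in dimension $3$. By (C), every $\varrho_v$ therefore occurs for the split space
of dimension $5$. An irreducible principal series is not a component of the Weil representation of a line.
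So its first occurrence in the split tower is in dimension at least $3$, and by (C) it occurs for the nonsplit space of dimension $5$.
Thus all local lifts at the finite places are nonzero. The Euler product $L^S(3,\Omega_U)$ converges absolutely and is nonzero.
The assertion follows from (B) and Lemma 2.1.

\bigskip

\centerline{\S3. Construction of the motive}

\medskip

{\bf 3.1.} By \S2.1, we can choose a cuspidal representation of $\Mp(\A)$ which is antiholomorphic
at one real place $\sigma_0$, holomorphic at the others, and corresponds to a quadratic twist
$\Omega_1=\Omega\otimes\chi_0$. Changing the type at two real places does not change the product of the signs.
Hence for every $\sigma\in J$ there is a cuspidal $\varrho^{(\sigma)}$, with the same finite part,
which is antiholomorphic exactly at $\sigma$.

Choose a finite place $v_0$ at which this finite part is an irreducible principal series.
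By the theorem of Hasse--Minkowski, there is a quinary space $V$ of determinant $1$,
of signature $(3,2)$ at $\sigma_0$ and positive definite at the other real places,
which is split at every finite place other than $v_0$. For each $\sigma$ there is also a space $V^{(\sigma)}$
with the same localizations as $V$ at the finite places, of signature $(3,2)$ at $\sigma$ and positive definite elsewhere.
Put
$$
\Pi^{(\sigma)}=\Theta_{V^{(\sigma)}}(\varrho^{(\sigma)}).
$$
Let $d\in F^\times$ be negative at $\sigma$ only. Proposition 2.2 applies to $dV^{(\sigma)}$ and
$(\varrho^{(\sigma)})^d$. Hence $\Pi^{(\sigma)}\neq0$. By (A) and (E), its component at $\sigma$ is $\mathcal D_{l_\sigma}$,
its component at $\tau\neq\sigma$ is $\mathcal V_{l_\tau}$, and its finite part $\Pi_f$ is independent of $\sigma$.

Let $Y$ be the Shimura variety of ${\rm Res}_{F/\Q}\SO(V)$. It is of abelian type, and at each neat level it is a smooth projective
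threefold over $F$. By Milne--Shih [MS2] (cf.\ also [M]), its complex fibre at $\sigma$ is
$$
Y_\sigma=\SO(V^{(\sigma)})(F)\backslash\big(D\times\SO(V)(\A_f)\big),
$$
where $D$ is the space of oriented negative planes in $V^{(\sigma)}_\sigma$.
By [MS1], the real Frobenius acts by reversing the orientation of the plane.
Let $\mathcal V$ be the local system attached to $\otimes_\tau\mathcal V_{l_\tau}$.
It is defined over the Galois closure of $F$ and has weight $0$. Cohomology groups without a specified level
are direct limits over the levels.

\proclaim Proposition 3.1. The representation $\Pi_f$ occurs in $H^*(Y_\sigma,\mathcal V)$ with multiplicity two.
Its isotypic part lies in degree $3$ and comes from $\Pi^{(\sigma)}$.
\par
{\bf Proof.} By Matsushima's formula and (E), it is enough to show that there is no irreducible automorphic representation $\Pi'$,
orthogonal to $\Pi^{(\sigma)}$, which has the finite part $\Pi_f$ and contributes to the cohomology.
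The function (2.1) has a pole at $s=3/2$. By (D) and (A), an extension of such a $\Pi'$ lifts to a nonzero
irreducible cuspidal representation $\varrho'$. By (C) and the Howe duality, $\varrho'$ has the same finite part as $\varrho^{(\sigma)}$.
In particular $\Omega(\varrho')=\Omega_1$. By (E), $\varrho'$ is holomorphic at every $\tau\neq\sigma$.
The condition on the product of the signs now determines its component at $\sigma$, and
multiplicity one gives $\varrho'=\varrho^{(\sigma)}$. Then $\Pi'$ is not orthogonal to the lift of $\varrho^{(\sigma)}$,
which is a contradiction.

\medskip

{\bf 3.2.} Every conjugate $\Pi_f^\alpha$, $\alpha\in{\rm Aut}(\C)$, occurs in the cohomology with coefficients in $\mathcal V^\alpha$.
Hence it is unitary. It is also self-dual, as is every irreducible representation of an odd orthogonal group
([MVW], Chapter 4). So the field of rationality of $\Pi_f$ is a totally real number field.
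Let $E$ be a totally real number field containing this field, the Hecke eigenvalues of $\Omega$ and the Galois closure of $F$.
Since $\Pi_f$ occurs exactly once in the minus part of $H^3(Y_\sigma,\mathcal V)$ under $F_\sigma$, it has a model over $E$.
We define
$$
M_1={\rm Hom}_{\SO(V)(\A_f)}\big(\Pi_f,H^3(Y,\mathcal V)\big),\qquad M=M_1\otimes\chi_0 .
$$
As is customary for Shimura varieties, the word motive refers here to the system of realizations
so obtained (cf.\ [M]). If all $k_\tau$ are $4$, then $\mathcal V$ is trivial and $M_1$ is cut out of
a smooth projective threefold by Hecke correspondences.

\proclaim Proposition 3.2. The motive $M_1$ has rank two, and $L(s,M_1)=L(s,\Omega_1)$.
\par
{\bf Proof.} The rank is given by Proposition 3.1. Let $v$ be a good prime of degree one and norm $q$.
Let $a$, $a^{-1}$ be the unitary Satake parameters of $\Omega_1$ at $v$.
We use the Eichler--Shimura congruence relation for Shimura varieties of abelian type ([DHKZ], \S5.6).
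It says that the Frobenius at $v$, acting on the $\lambda$-adic cohomology, is annihilated by the Hecke polynomial.
By (2.1), the roots of this polynomial on $\Pi_f$ are $q^{3/2}a$, $q^{3/2}a^{-1}$, $q$ and $q^2$.

The group $H^3(Y,\mathcal V)$ is pure of weight $3$ ([P], \S5.6). So the last two roots are not eigenvalues.
By Poincar\'e duality and the self-duality of $\Pi_f$, the pair of eigenvalues on $M_1$ is stable under
$x\mapsto q^3/x$. Hence it is $\{q^{3/2}a,q^{3/2}a^{-1}\}$.
By Chebotarev's theorem, the $\lambda$-adic realization of $M_1$ is the irreducible Galois representation attached to $\Omega_1$.
The $L$-function of this representation is $L(s,\Omega_1)$ (cf.\ [B]). This completes the proof.

\bigskip

\centerline{\S4. Conjugates of the generating series}

\medskip

{\bf 4.1.} From now on we fix $\sigma\in J$ and an element $d\in F^\times$ which is negative at $\sigma$ only. Put
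$$
W=dV^{(\sigma)},\qquad \varrho=(\varrho^{(\sigma)})^d .
$$
Then $W$ has signature $(2,3)$ at $\sigma$, $\varrho$ is holomorphic at every real place, and
$\Theta_W(\varrho)=\Pi^{(\sigma)}$. Choose also a totally positive definite quinary space $W^+$ of determinant $1$.
We take it to be split at all finite places but at most one, at which $\varrho$ is an irreducible principal series.
Proposition 2.2 applies to both $W$ and $W^+$, and
\begin{equation}
\Omega_W=\Omega_1,\qquad\Omega_{W^+}=\Omega_1\otimes\chi_d .
\tag{4.1}
\end{equation}
The letter $U$ will stand for either of these two spaces.

Put $\mathcal H_W=H^3(Y_\sigma,\mathcal V)$. Let $\mathcal H_{W^+}$ be the space of locally constant
$\SO(W^+)(F)$-equivariant functions on $\SO(W^+)(\A_f)$ with values in $\otimes_\tau\mathcal V_{l_\tau}$.
Both spaces are defined over $E$. An element $\alpha\in{\rm Aut}(\C)$ maps them semilinearly onto the same spaces for the
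conjugate weights.

For a Schwartz--Bruhat function $\phi$ on $U(\A_f)$, the theta series of $\phi_\infty\otimes\phi$ defines
a holomorphic Hilbert modular form of weight $\kappa=(\kappa_\tau)$ with coefficients in $\mathcal H_U$,
$$
Z_U(\phi)=\sum_\xi Z_U(\xi,\phi)\,e^{2\pi i\sum_\tau\tau(\xi)z_\tau}.
$$
For $W^+$ this is classical, and
$$
Z_{W^+}(\xi,\phi)(h)=\sum_{(y,y)=2\xi}\phi(h^{-1}y)\,\bigotimes_\tau P(\tau(y)^{\otimes l_\tau}).
$$
For $W$ it is the theorem of [KM] and [FM], Theorem 1.1. The theta series is a closed $3$-form, and its class is a cusp form.
On each component of $Y_\sigma$, the coefficient $Z_W(\xi,\phi)$ is the Poincar\'e dual of the sum of the totally geodesic cycles $C_y$,
$(y,y)=2\xi$, taken with the coefficients $\phi(h^{-1}y)\otimes_\tau P(\tau(y)^{\otimes l_\tau})$.
In [FM] the coefficient system is nontrivial only at $\sigma$. The argument there is local at $\sigma$, and the factors
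$\phi^+_{l_\tau}$ at the other places multiply the term belonging to $y$ by a parallel section. So the same proof applies.

The form $\phi_{l_\sigma}$ depends on an orientation of the negative $3$-space and changes its sign with it.
This orientation is determined by that of the complementary plane, which is reversed by $F_\sigma$. Therefore
\begin{equation}
F_\sigma Z_W(\xi,\phi)=-Z_W(\xi,\phi).
\tag{4.2}
\end{equation}
Let $\alpha$ act on modular forms through their Fourier coefficients, and on $\phi$ through its values.
The description of the coefficients and the definition of the theta series give
\begin{equation}
Z_U(\phi)^\alpha=Z_U(\phi^\alpha),\qquad r(x)Z_U(\phi)=Z_U(\omega(x)\phi),\quad x\in\Mp(\A_f).
\tag{4.3}
\end{equation}

{\bf 4.2.} Define $t_\alpha\in\widehat{\mathbf Z}^\times$ by $\alpha(\psi(b))=\psi(t_\alpha b)$, $b\in\A_f$.
Let $x\mapsto x^\alpha$ be the automorphism of $\Mp(\A_f)$ induced by the conjugation by ${\rm diag}(t_\alpha,1)$.
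Then
\begin{equation}
(\omega(x)\phi)^\alpha=\omega(x^\alpha)\phi^\alpha .
\tag{4.4}
\end{equation}
In fact both sides define a genuine representation which intertwines, in the prescribed way, the Schr\"odinger representation
for the character $\alpha\circ\psi$. Such a representation is unique, since $\SL(2,F_v)$ is perfect.
In particular $\omega(x)$ preserves the $\Qc$-valued functions.

Let $\mathcal M$ be the space spanned by the components of all $Z_W(\phi)$ and $Z_{W^+}(\phi)$.
By (4.3) and (4.4), it is defined over $\Qc$, and
\begin{equation}
(r(x)f)^\alpha=r(x^\alpha)f^\alpha,\qquad f\in\mathcal M .
\tag{4.5}
\end{equation}
Let $A$ be the space of holomorphic forms of weight $\kappa$ in $\varrho$. It is an irreducible $\Mp(\A_f)$-module.
By multiplicity one and by the Satake parameters of Eisenstein series, $A$ is a direct summand of the space of holomorphic
modular forms, and no subquotient of the complement is isomorphic to $A$.
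Proposition 2.2 then shows that $A$ is contained in the span of the components of the $Z_U(\phi)$, for each of the two spaces $U$.

By Proposition 3.1 and (A), $A$ is exactly the span of the components of the $Z_W(\phi)$ along the $\Pi_f$-isotypic part of $\mathcal H_W$.
Hence $A$ is defined over $\Qc$. By (4.5), $A^\alpha$ is an irreducible module of cusp forms, and so it generates a cuspidal
representation $\varrho^\alpha$. Its lift to $W$ has the finite part $\Pi_f^\alpha$. Consequently (4.1) holds for $\varrho^\alpha$
with $\Omega_1^\alpha$ in place of $\Omega_1$. Since $\Pi_f^\alpha$ has multiplicity two, this lift accounts for its whole isotypic part.
By (E), the Hodge types of $M_1$ are therefore as in Lemma 1.1 at every embedding of $E$.

Fix a nonzero $g\in A$ with Fourier coefficients in $\Qc$.

\proclaim Lemma 4.1. For each $U$ there are a $\Qc$-valued function $\phi_U$ and a nonzero $\Qc$-rational
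$\gamma_U\in\mathcal H_U$ such that
$Z_U(\phi_U^\alpha)=\gamma_U^\alpha\otimes g^\alpha$ for every $\alpha\in{\rm Aut}(\C)$.
\par
{\bf Proof.} Let $K'$ be a small open compact subgroup of $\Mp(\A_f)$ which fixes $g$.
The space $\mathcal M^{K'}$ is finite dimensional. By what we have just said and the density theorem, the image of the Hecke algebra of level $K'$
in ${\rm End}(\mathcal M^{K'})$ contains ${\rm End}(A^{K'})$ as a direct factor.
All of this is defined over $\Qc$. Hence the Hecke algebra contains a $\Qc$-valued element $p$ such that
\begin{equation}
r(p)\mathcal M=\C g,\qquad r(p)g=g .
\tag{4.6}
\end{equation}
Since $g$ is a linear combination of components of the series $Z_U(\phi)$, there is a factorizable $\Qc$-valued function
$\phi_U^0$ with $r(p)Z_U(\phi_U^0)\neq0$. Put $\phi_U=\omega(p)\phi_U^0$.
By (4.3) and (4.6), $Z_U(\phi_U)=\gamma_U\otimes g$ with $\gamma_U$ nonzero and rational over $\Qc$.
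Applying $\alpha$, we obtain the assertion.

\medskip

{\bf 4.3.} For a function $\phi$ on $U(\A_f)$, we define an operator on $A$ by
$$
T(\phi)=\int_{\SL(2,\A_f)}(\phi,\omega(x)\phi)\,r(x)\,dx .
$$

\proclaim Lemma 4.2. There is $\nu_U\in\Qc$ such that, for every $\alpha\in{\rm Aut}(\C)$,
$$
T(\phi_U^\alpha)g^\alpha=\alpha(\nu_U)\,|N\det U|^{-1/2}D_F^{-5/2}\,
\frac{L(3,\Omega_U^\alpha)}{\zeta_F(4)}\,g^\alpha .
$$
\par
{\bf Proof.} Put $p^*(x)=\overline{p(x^{-1})}$. A change of variables gives
$$
T(\phi_U)=r(p)\,T(\phi_U^0)\,r(p^*).
$$
By (4.6), $g$ is an eigenvector. The operators $r(p)$ and $r(p^*)$ are compatible with $\alpha$, by (4.5) and because $p$ has values in $\Qc$.
It remains to treat $T(\phi_U^0)$ on $A^{K'}$. We may shrink $K'$ so that it is a product of local groups and fixes $\phi_U^0$.

The self-dual measure on $U(\A_f)$ is $|N\det U|^{-1/2}D_F^{-5/2}$ times a measure which takes rational values on open compact sets.
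We remove this constant. Then, by (4.4), $\alpha$ carries $(\phi_U^0,\omega(x)\phi_U^0)$ to the corresponding inner product formed with
$(\phi_U^0)^\alpha$ and $x^\alpha$. Let $S$ be a finite set of finite places outside which all data are unramified.
By (B), the places outside $S$ contribute the scalar $L^S(3,\Omega_U)/\zeta_F^S(4)$. The omitted Euler factors are nonzero, lie in $E$,
and are compatible with $\alpha$.

Let $v\in S$ have norm $q$ and a prime element $\varpi$. Let $T_j$ be the part of the local integral over the double coset of
${\rm diag}(\varpi^j,\varpi^{-j})$ under $\SL(2,\mathcal O_v)$, $j\geq0$. It is a finite linear combination of operators $r(x)$.
The map $x\mapsto x^\alpha$ preserves this double coset and the measure. Hence $T_j$ is compatible with $\alpha$.
For large $j$, the matrix coefficients of $\omega$ and of $\varrho_v$ along the torus satisfy linear recurrences in $j$.
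So $\sum_jT_jX^j$ is a rational function of $X$. The matrix coefficient of $\omega$ is $O(q^{-5j/2})$, the double coset has volume $O(q^{2j})$,
and $\varrho$ is unitary. Thus the series converges in a neighbourhood of $X=1$. The same holds for all conjugate data.
Therefore the value at $X=1$, which is the local integral, is rational over $\Qc$ and compatible with $\alpha$.
This completes the proof.

\bigskip

\centerline{\S5. Proof of the Theorem}

\medskip

{\bf 5.1.} Fix a neat level $K$ which fixes $\phi_W$, and write $Y_K$ for the fibre at $\sigma$ at this level.
We give it the metric of \S2.3. The curvature tensor has rational components in the basis $\omega_{a\mu}$,
and the Euler form is not zero. By the theorem of Gauss--Bonnet,
\begin{equation}
{\rm vol}(Y_K)\in(2\pi)^3\,\Q^\times .
\tag{5.1}
\end{equation}
Let $\|\gamma_W\|$ be the $L^2$-norm of the harmonic form on $Y_K$ which represents $\gamma_W$.
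Let $\|\gamma_{W^+}\|$ be the $L^2$-norm for the invariant measure of mass $1$ on $\SO(W^+)(F)\backslash\SO(W^+)(\A_f)$.

\proclaim Proposition 5.1. There is a nonzero $b_1\in\Qc$ such that, for every $\alpha\in{\rm Aut}(\C)$,
$$
\|\gamma_W^\alpha\|^2=\alpha(b_1)\,|Nd|^{-1/2}\,
\frac{L(3,\Omega_1^\alpha)}{L(3,\Omega_1^\alpha\otimes\chi_d)} .
$$
\par
{\bf Proof.} We take the Petersson product of the theta series with $g$. By Lemma 4.1, the lift
$\theta(\phi_\infty\otimes\phi_U,g)$ represents $(g,g)\gamma_U$. For $U=W$ it is a differential form with coefficients in $\Pi^{(\sigma)}$.
Hence it is harmonic by (E), and it may be computed with $\phi_{l_\sigma}'$ in place of $\phi_{l_\sigma}$.
Put $Z'=\prod_{\tau\neq\sigma}Z(\phi_{l_\tau}^+)$. Applying (2.2) to each component, we get
\begin{align*}
(g,g)^2\,\|\gamma_W\|^2&={\rm vol}(Y_K)\,Z(\phi_{l_\sigma}')\,Z'\cdot(T(\phi_W)g,g),\\
(g,g)^2\,\|\gamma_{W^+}\|^2&=Z(\phi_{l_\sigma}^+)\,Z'\cdot(T(\phi_{W^+})g,g).
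\end{align*}
Both left-hand sides are positive, so $\nu_W$ and $\nu_{W^+}$ are nonzero.
The same two formulas hold for the data conjugate under $\alpha$. We divide the first by the second.
Since $\det W/\det W^+$ is $d$ times a square, Lemma 2.1, Lemma 4.2 and (4.1) give
$$
\frac{\|\gamma_W^\alpha\|^2}{\|\gamma_{W^+}^\alpha\|^2}
=c\cdot\frac{6\,{\rm vol}(Y_K)}{(2\pi)^3}\cdot\alpha\Big(\frac{\nu_W}{\nu_{W^+}}\Big)\,|Nd|^{-1/2}\,
\frac{L(3,\Omega_1^\alpha)}{L(3,\Omega_1^\alpha\otimes\chi_d)}
$$
with $c\in\Q^\times$ independent of $\alpha$. The second factor is rational by (5.1).
Finally $\|\gamma_{W^+}\|^2$ is a finite sum, with rational weights, of values of the $E$-rational bilinear form on
$\otimes_\tau\mathcal V_{l_\tau}$ at a $\Qc$-rational vector and its complex conjugate.
Hence it lies in $\Qc$, and $\|\gamma_{W^+}^\alpha\|^2=\alpha(\|\gamma_{W^+}\|^2)$. This completes the proof.

\medskip

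Let $t_\sigma$ be the invariant of \S1.1 for $M_1$, and let $t_\sigma(\alpha)$ be its component at the embedding $\alpha|E$.

\proclaim Proposition 5.2. There is a nonzero $b_2\in\Qc$ such that
$\|\gamma_W^\alpha\|^2=\alpha(b_2)\,i\,t_\sigma(\alpha)$ for every $\alpha\in{\rm Aut}(\C)$.
\par
{\bf Proof.} Let $\langle\ ,\ \rangle$ be the cup product on $H^3(Y_K,\mathcal V)$, formed with the bilinear form which $W$ induces on $\mathcal V$.
It is defined over $E$. The harmonic form $\gamma=\gamma_W^\alpha$ is a sum of forms of bidegrees $(3,0)$ and $(0,3)$.
On such forms the Hodge star is $\eta I$, where $I$ is the operator of \S1.1 and $\eta=\pm1$ depends only on the convention for the orientation.
By (2.3), the coefficients of $\gamma$ at $\sigma$ lie in the tensor powers of the positive plane.
There the Hodge metric is given by the bilinear form of $W$, as it is at the definite places. Therefore
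$$
\|\gamma\|^2=\eta\,\langle\gamma,I\bar\gamma\rangle .
$$
The class $\gamma_W$ is $\Pi_f$-isotypic, and by (4.2) it lies in the minus part. So $\gamma_W=y\otimes e^-$ with a $\Qc$-rational vector
$y\in\Pi_f^K$. Since $E$ is totally real, (1.2) gives
$$
\|\gamma_W^\alpha\|^2=\eta\,i\,t_\sigma(\alpha)\,\alpha\big(\langle y\otimes e^-,\bar y\otimes e^+\rangle\big).
$$
The last factor is not zero because $\gamma_W\neq0$. This completes the proof.

\medskip

{\bf 5.2.} By Propositions 5.1 and 5.2, we have
$$
t_\sigma(\alpha)\cdot i|Nd|^{1/2}\cdot\frac{L(3,\Omega_1^\alpha\otimes\chi_d)}{L(3,\Omega_1^\alpha)}=\alpha(b_1/b_2).
$$
The left-hand side depends only on $\alpha|E$. Hence $b_1/b_2\in E^\times$.
Since $Nd<0$, the number $i|Nd|^{1/2}$ is a square root of $Nd$. The Gauss sum $G(\chi_d)$ is a nonzero rational multiple of it,
because the restriction of $\chi_d$ to the ideles of $\Q$ is the character of $\Q(\sqrt{Nd})$.
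In view of (1.1), we have proved (3) for $M_1$ with $\chi=\chi_d$.

The point $s=3$ is critical, and the two values in (3) are not zero. By (1), they belong to the signs
$\varepsilon_1=(-,\dots,-)$ and $\sigma\varepsilon_1$. So (3) is the formula (2) for $M_1$ and the pair $(\varepsilon_1,\sigma\varepsilon_1)$.
The place $\sigma$ was arbitrary, and $M_1$ does not depend on it.
Twisting by $\chi_0$ multiplies the signs on both sides of (2) by $(\chi_{0,\tau}(-1))_\tau$.
Together with Proposition 3.2, this proves that $L(s,M)=L(s,\Omega)$ and that (i) holds with
$\varepsilon_0(\tau)=-\chi_{0,\tau}(-1)$.

Put $w^\varepsilon=u^\varepsilon/\prod_\sigma c_\sigma^{\varepsilon(\sigma)}$. Suppose that $J=\{\sigma,\tau\}$.
By (i), we have $w^{\varepsilon_0}\sim w^{\sigma\varepsilon_0}\sim w^{\tau\varepsilon_0}$.
Since $\tau\varepsilon_0=-\sigma\varepsilon_0$, (1.3) gives
$w^{\varepsilon_0}w^{-\varepsilon_0}\sim w^{\sigma\varepsilon_0}w^{\tau\varepsilon_0}$.
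So the four quantities $w^\varepsilon$ are equivalent, which is (2). By Lemma 1.1, we obtain (ii).

For general $n$, (i) and (1.4) show that $d_\sigma^-/d_\sigma^+$ and $c_\sigma^-/c_\sigma^+$ differ by an algebraic factor for every $\sigma$.
Using (1.4) once more, we obtain (iii). This completes the proof of the Theorem.

\bigskip

\centerline{\S6. An example and a comparison}

\medskip

{\bf Example 6.1.} Let $F=\Q(\sqrt5)$ and let $\Omega$ be the eigenform of level one and weight $(10,6)$.
It occurs on no Shimura curve. We use the completed $L$-function $R(s,\Omega)$ of [Y3], whose center is $s=5$.
Its arguments $5$, $6$, $7$ correspond to $m=2$, $3$, $4$ in our normalization.
Yoshida found $R(7,\Omega)/R(5,\Omega)=4$ ([Y3], Example 6.4). The Theorem supplies the value in between:
$$
\frac{R(6,\Omega)}{R(5,\Omega)}\sim\frac{c_\sigma^-c_\tau^-}{c_\sigma^+c_\tau^+}.
$$
Here $M_\sigma$ and $M_\tau$ have the Hodge types $(6,-3)$, $(-3,6)$ and $(4,-1)$, $(-1,4)$.

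\medskip

Finally we compare our construction with the one using Shimura curves.

(1) A Shimura curve is attached to a ternary space with one indefinite real place.
For even $n$, that space is anisotropic at some finite place, and a principal series does not lift there.
A quinary space must also be nonsplit at a finite place for suitable $n$, but by (C) this is no obstruction.
Moreover the inner product formula involves $L(3,\Omega)$ in place of the central value, so no nonvanishing theorem is needed.

(2) A definite quinary space receives only forms of weight at least $5/2$.
This is the reason for the condition $k_\tau\geq4$. Oda's original conjecture in weight two is not settled by this method
when there is no Shimura curve.

(3) The special cycles see the Betti structure of $M$, but not the rational structure of its de Rham realization.
For this reason we have not proved that the common factor $w^\varepsilon$ of \S5.2 is the one predicted by Deligne.
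Nor have we proved that the isomorphism in (ii) is induced by an algebraic cycle.

\bigskip

\end{document}
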